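# Geodesics in non-amenable covers obey a three-halves law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a regular cover of a closed negatively curved manifold, with critical exponent $\delta>0$ and an arbitrary non-amenable deck group. We prove that the number of geodesic arcs of length at most $T$ between two points, multiplied by $T^{3/2}e^{-\delta T}$, has a finite limit. The same holds for closed geodesics with $T^{5/2}$ in place of $T^{3/2}$. Neither exponent can be increased.

The bound $O(T^{-3/2}e^{\delta T})$ extends to normal subgroups with non-amenable quotient in any group acting geometrically with a contracting element.

## 1. Introduction

On a closed negatively curved manifold of entropy $h$, the number of primitive closed geodesics of length at most $T$ is equivalent to $e^{hT}/hT$ [Ma]. These geodesics behave like primes, and regular covers behave like Galois extensions. One would then like to count the primes that split completely, i.e. the closed geodesics whose lifts are closed. This is the basic case of the geometric Chebotarev problem (see [Ka1, Section 1.5]).

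The classical answers rest on harmonic analysis on the deck group. This paper obtains an asymptotic statement from non-amenability alone.

### 1.1. Counting in covers

Let $M=\Gamma\backslash X$ be a closed Riemannian manifold of negative curvature with universal cover $X$. Let $N\neq\{1\}$ be a normal subgroup of $\Gamma$ and $G=\Gamma/N$. For $x,y\in X$, set
$$n(x,y;T)=\#\{\gamma\in N:\ d(x,\gamma y)\le T\},\qquad \delta=\limsup_{T\to\infty}T^{-1}\log n(x,y;T).$$
Let $\pi_N(T)$ be the number of oriented primitive closed geodesics of $M$ of length at most $T$ whose conjugacy class lies in $N$.

Asymptotic formulae are known when $G$ is finite [PP] or abelian [PhS, KS, PoS]. For $G=\mathbb Z^d$, the two counting functions are of order $T^{-d/2}e^{hT}$ and $T^{-1-d/2}e^{hT}$. Nilpotent covers of hyperbolic surfaces are studied in [Ka1, Ka2].

### 1.2. Non-amenable deck groups

The group $G$ is non-amenable if and only if $\delta<h$ [Ro2, DS], and one always has $\delta>h/2$ [MYJ]. In the non-amenable case the Poincaré series of $N$ converges at $\delta$ [MYJ], so that $n(x,y;T)=o(e^{\delta T})$. To our knowledge, this was the best estimate valid for all such covers. Results of this kind for groups with a contracting element are in [AC, Co]. When $G$ is hyperbolic, the conformal measures of $N$ are described in [BS].

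The exponent $3/2$ is familiar from random walks on hyperbolic groups [GL, Go] and Brownian motion on $X$ [LL]. It is conjectured in [Ta] to give an upper bound for random walks on all transient transitive graphs. These processes have a Markov property and a self-adjoint generator, and geodesic counting in variable curvature has neither.

### 1.3. Main result and outline

**Theorem 1.1.** *In the setting of Section 1.1, suppose that $G$ is non-amenable. Then the limits*
$$\lim_{T\to\infty}T^{3/2}e^{-\delta T}n(x,y;T)\quad(x,y\in X),\qquad \lim_{T\to\infty}T^{5/2}e^{-\delta T}\pi_N(T)$$
*exist and are finite. They are either all positive or all zero.*

The upper bound needs much less than negative curvature. An isometry is *contracting* if its orbit is a quasi-geodesic, and balls disjoint from this orbit have closest-point projections to it of uniformly bounded diameter.

**Theorem 1.2.** *Let $\Gamma$ act properly and cocompactly by isometries on a proper geodesic space $X$, with a contracting element. Let $N$ be an infinite normal subgroup such that $G=\Gamma/N$ is non-amenable. Then $n(x,y;T)=O(T^{-3/2}e^{\delta T})$.*

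This covers word metrics on hyperbolic and relatively hyperbolic groups, as well as CAT(0) groups with a rank one element.

**Remark 1.3.** Both cases of Theorem 1.1 occur (Appendix A), so the exponents are optimal. Positive limits are computed in (1.2), (1.3) and (3.10). We do not classify the covers for which they vanish.

### 1.4. Steps of the proof

Fix $o\in X$. We write $|\gamma|=d(o,\gamma o)$, $\bar\gamma$ for the image of $\gamma$ in $G$, and $e$ for the identity of $G$. The symbols $\lesssim$ and $\asymp$ hide positive multiplicative constants. For $g\in G$, define
$$a_n(g)=\sum_{\bar\gamma=g,\ n\le|\gamma|<n+1}e^{-\delta|\gamma|},\qquad P_s(g)=\sum_{\bar\gamma=g}e^{-s|\gamma|},\qquad \Theta(R)=\sum_{\gamma\in N,\ |\gamma|>R}e^{-\delta|\gamma|}.$$
The proof has three steps: upper bounds, an averaged limit, and a pointwise limit.

**Proposition 1.4.** *In the setting of Theorem 1.2:*

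1. $\|a_n\|_\infty+\|a_n\|_2^2\lesssim(1+n)^{-3/2}$.
2. *If $\Theta(R)=o(R^{-1/2})$, then $\|a_n\|_\infty=o(n^{-3/2})$.*
3. *$P_\delta\in\ell^p(G)$ for all $p>2$.*

**Proposition 1.5.** *In the setting of Theorem 1.1, $\sqrt R\,\Theta(R)$ has a limit $2c_*\in[0,\infty)$ as $R\to\infty$.*

In negative curvature, we identify $\gamma$ with $\gamma o$ and put $\overline X=X\cup\partial X$. Let $(\xi|\eta)_x$ be the Gromov product based at $x$, with $x=o$ by default. The Busemann function is $b_\xi(x)=d(o,x)-2(x|\xi)$ for $\xi\in\overline X$. Dirac masses are denoted by $\mathsf D$.

**Proposition 1.6.** *If $c_*>0$, there is a probability measure $m$ of full support on $(\partial X)^2$ such that, vaguely on $\overline X^2\times\mathbb R$,*
$$\mathcal E_T:=T^{3/2}\sum_{\gamma\in N}e^{-\delta|\gamma|}\,\mathsf D_{(\gamma,\gamma^{-1},|\gamma|-T)}\ \longrightarrow\ c_*\,m\otimes dt.$$

*Proof of Theorem 1.2.* The group $N$ contains independent contracting elements (Section 2.1), so $\delta>0$. It suffices to sum the bounds on $e^{\delta n}a_n(e)$ from Proposition 1.4. ∎

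*Proof of Theorem 1.1.* We pass from arcs to closed geodesics as in [Ro1]. Fix $\chi\in C_c(X)$ with $\chi\ge0$ and $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$. Let $\chi[\xi,\eta]$ be its integral along the geodesic $[\xi,\eta]$. The function
$$\kappa(\xi,\eta)=e^{2\delta(\xi|\eta)}\chi[\xi,\eta],$$
extended by $0$ to the diagonal of $\partial X$, is continuous on $\overline X^2$.

Let $\ell(\gamma)$ be the translation length of $\gamma\ne1$ and $\gamma^\pm$ its fixed points. The sum of $\chi[\gamma^+,\gamma^-]$ over a conjugacy class is the primitive period of the corresponding geodesic. Hence the total length of the geodesics counted by $\pi_N(T)$ is
$$\Sigma(T)=\sum_{\gamma\in N\setminus\{1\},\ \ell(\gamma)\le T}\chi[\gamma^+,\gamma^-]+O(T^2e^{hT/2}).$$
The error is negligible since $\delta>h/2$, and the sum is $\lesssim n(o,o;T+C)$. If $c_*=0$, all the limits therefore vanish by Proposition 1.4.

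Suppose $c_*>0$. For fixed $x,y$, as $|\gamma|\to\infty$,
$$d(x,\gamma y)=|\gamma|+b_\gamma(x)+b_{\gamma^{-1}}(y)+o(1).\tag{1.1}$$
Use Proposition 1.6 for the terms with $T-A<d(x,\gamma y)\le T$ and Theorem 1.2 for the others. Letting $A\to\infty$ gives
$$T^{3/2}e^{-\delta T}n(x,y;T)\to\frac{c_*}{\delta}\int e^{-\delta b_\xi(x)-\delta b_\eta(y)}dm(\xi,\eta).\tag{1.2}$$
If $|\gamma|\to\infty$ with $(\gamma|\gamma^{-1})$ bounded, then $\ell(\gamma)=|\gamma|-2(\gamma|\gamma^{-1})+o(1)$ and $\chi[\gamma^+,\gamma^-]=\chi[\gamma,\gamma^{-1}]+o(1)$. Only such elements contribute to $\Sigma(T)$. The same argument, followed by partial summation, gives
$$T^{5/2}e^{-\delta T}\pi_N(T)\to\frac{c_*\bar\kappa}{\delta},\qquad\bar\kappa:=\int\kappa\,dm>0.\tag{1.3}$$
∎

Section 2 collects the geometric tools, and the three propositions are proved in Section 3.

## 2. Background

### 2.1. Cutting and joining geodesics

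We work in the setting of Theorem 1.2 and use Yang's extension lemma [Ya] in the following form.

**(E)** *There are a finite set $E\subset N$ and $c_0>0$ such that, for all $\alpha,\beta\in\Gamma$, some $\nu\in E$ has this property: every geodesic from $o$ to a point within $c_0$ of $\alpha\nu\beta o$ passes within $c_0$ of $\alpha o$.*

Indeed, $N$ contains a contracting element [ACT], hence three independent ones by conjugation. Any point projects far from $o$ on at most one of their axes. So on one of the axes, both $\alpha^{-1}o$ and $\beta o$ project near $o$. Let $\nu$ be a high power of the corresponding element. Then (E) holds because projections are coarsely Lipschitz, and a geodesic whose endpoints have distant projections passes near both projections.

We say that $\alpha\nu\beta$ *joins* $\alpha$ and $\beta$. It has image $\bar\alpha\bar\beta$ and length $|\alpha|+|\beta|+O(1)$. Joining is boundedly many-to-one once $\lfloor|\alpha|\rfloor$ is prescribed. Conversely, by cocompactness we can *cut* any $\gamma$ at a time $t\le|\gamma|$, writing $\gamma=\alpha\beta$ with $|\alpha|=t+O(1)$ and $|\beta|=|\gamma|-t+O(1)$. Thus, for some constant $c$,
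$$a_k*a_l\lesssim\sum_{|i|\le c}a_{k+l+i},\qquad a_{k+l}\lesssim\sum_{|i|,|j|\le c}a_{k+i}*a_{l+j}.\tag{2.1}$$

Put $p(s)=P_s(e)$ and $B_s=\|P_s\|_2^2=P_s*P_s(e)$. By (2.1), uniformly in $s\in(\delta,\delta+1]$,
$$B_s\asymp-p'(s),\qquad P_s*P_s*P_s(e)\asymp p''(s).\tag{2.2}$$
We view $P_s$ as the symmetric kernel $P_s(x,y)=P_s(x^{-1}y)$ on $G$. The triangle inequality gives the Harnack bound $P_s(x\bar\gamma,y)\le e^{s|\gamma|}P_s(x,y)$.

Finally, the operator norms on $\ell^2(G)$ satisfy
$$\sup_k\|a_k\|_{\rm op}<\infty.\tag{2.3}$$
Indeed $a_k$ is symmetric, so $\|a_k\|_{\rm op}=\lim_n a_k^{*2n}(e)^{1/2n}$. By (2.1), $a_k^{*2n}(e)\le C^{2n}\max_{j\le2n(k+c)}a_j(e)$, and $a_j(e)$ grows subexponentially.

### 2.2. Conformal measures

We now work in the setting of Theorem 1.1. The group $\Gamma^2$ acts on finite measures on $(\partial X)^2$ by
$$(\alpha,\beta)\cdot\mu=e^{\delta b_\xi(\alpha)+\delta b_\eta(\beta)}\,(\alpha,\beta)_*\mu.$$
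Call $\mu$ *conformal* if it is fixed by the fibre product $\Delta=\{(\alpha,\beta):\bar\alpha=\bar\beta\}$. In this case
$$f(\bar\alpha,\bar\beta)=\int e^{-\delta b_\xi(\alpha)-\delta b_\eta(\beta)}d\mu$$
is a well-defined left-invariant kernel on $G$. It is the mass of $(\alpha,\beta)^{-1}\cdot\mu$. Call $\mu$ *admissible* if it is conformal and $f$ is bounded.

On the shadow $O_c(\alpha)=\{\xi\in\overline X:(\alpha|\xi)\ge|\alpha|-c\}$ we have $b_\xi(\alpha)=-|\alpha|+O(c)$. So a conformal measure satisfies
$$\mu(O_c(\alpha)\times O_c(\beta))\lesssim_c e^{-\delta(|\alpha|+|\beta|)}f(\bar\alpha,\bar\beta).\tag{2.4}$$
Moreover, for all $a,a'\in\Gamma\cup\partial X$,
$$\mu\{(\xi,\eta):\ (a|\xi)\le c_0,\ (a'|\eta)\le c_0\}\gtrsim\|\mu\|.\tag{2.5}$$
Indeed, by (E) and continuity, the translates of this set by $E^{-1}\times E^{-1}\subset\Delta$ cover $(\partial X)^2$. Since $\alpha^{-1}O_c(\alpha)=\{\xi:(\alpha^{-1}|\xi)\le c\}$, it follows that
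$$\mu(O_{c_0}(\alpha)\times O_{c_0}(\beta))\gtrsim e^{-\delta(|\alpha|+|\beta|)}\|\mu\|\qquad\text{for }(\alpha,\beta)\in\Delta.\tag{2.6}$$

The group $\Gamma$ acts on the space of horospheres $\partial X\times\mathbb R$ by $\gamma(\xi,t)=(\gamma\xi,t+b_\xi(\gamma^{-1}))$. We need Ledrappier's classification of invariant measures.

**Theorem 2.1** [Le]. *Let $N\ne\{1\}$ be normal in $\Gamma$. Every ergodic $N$-invariant Radon measure on $\partial X\times\mathbb R$ is quasi-invariant under translations of $\mathbb R$. Equivalently, it has the form $\sigma\otimes e^{\lambda t}dt$.*

## 3. Proofs

### 3.1. Proof of Proposition 1.4

We aim at the differential inequality $p''\gtrsim|p'|^3$, whose analogue for hyperbolic groups is central in [GL, Go]. In this subsection $P=P_s$, and constants are uniform in $s\in(\delta,\delta+1]$. The first lemma is a substitute for the strong Markov property.

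**Lemma 3.1.** *There is $C_0\ge1$ such that for all $x\in G$ and $S\subset G$, some $\sigma=\sigma_x^S:S\to[0,\infty)$ satisfies the following, where $\sigma P(y)=\sum_w\sigma(w)P(w,y)$.*

*(a) $\sigma P(y)\le C_0P(x,y)$ for all $y$.*

*(b) $P(x,y)\le C_0\,\sigma P(y)$ for $y\in S$.*

*(c) If $F\subset G$ is finite and $yF\cap S\neq\emptyset$, then $P(x,y)\le C_0\,\sigma P(y)+C_F\sum_{w\in yF'}\sigma(w)$. Here $C_F$ and the finite set $F'$ depend only on $F$.*

*Proof.* We may take $x=e$. Choose a geodesic $[o,\gamma o]$ for each $\gamma$. Let $\mathcal C(\alpha)$ be the set of $\gamma$ for which it passes within $c_0$ of $\alpha o$. Go through the elements $\alpha$ with $\bar\alpha\in S$ by non-decreasing length, and keep $\alpha$ if $\mathcal C(\alpha)$ is disjoint from the sets $\mathcal C(\alpha')$ of the elements already kept. Let $\sigma(w)$ be the sum of $e^{-s|\alpha|}$ over the kept $\alpha$ with $\bar\alpha=w$.

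By joining, the elements of $\mathcal C(\alpha)$ contribute $\gtrsim e^{-s|\alpha|}P(\bar\alpha,y)$ to $P(e,y)$. Disjointness gives (a).

If $\alpha o$ and $\gamma o$ are within $c_0$ of the same geodesic from $o$, then
$$|\alpha^{-1}\gamma|\le\big||\gamma|-|\alpha|\big|+4c_0.\tag{3.1}$$
When $\bar\gamma\in S$, this happens for some kept $\alpha$ with $|\alpha|\le|\gamma|$. Writing $\gamma=\alpha\cdot\alpha^{-1}\gamma$ proves (b).

For (c), let $\bar\gamma=y$ and $yg\in S$ with $g\in F$. Join $\gamma$ and a fixed lift of $g$ to get $\gamma'$. There is a kept $\alpha$ with $|\alpha|\le|\gamma'|$ such that $\alpha o$ and $\gamma'o$ are within $c_0$ of the same geodesic from $o$. By (E), so is $\gamma o$, and (3.1) holds. The $\gamma$ with $|\alpha|\le|\gamma|$ give the first term as in (b). For the others, $|\alpha^{-1}\gamma|$ is bounded in terms of $F$, and they give the second term. ∎

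Taking $S=\{w\}$ in (a) and (b) yields
$$P(x,w)P(w,y)\lesssim p(s)P(x,y).\tag{3.2}$$

Set $J=2C_0^4$ and $\tau=1/(8J^2)$. By Kesten's criterion, $G$ carries a finitely supported probability measure of operator norm at most $\tau/2$. Let $F$ be its support. We say that $w$ *separates* $y$ and $z$ if the function $\rho=P(\cdot,z)/P(\cdot,y)$ satisfies
$$\rho(wg)/\rho(w)\notin\big(\tfrac1{2J},2J\big)\quad\text{for some }g\in F.$$

**Lemma 3.2.** *For all $w,y\in G$, the sum of $P(w,z)^2$ over those $z$ such that $w$ separates $y$ and $z$ is $\gtrsim B_s$.*

*Proof.* Take $w=e$ and sample $z$ with law $P(e,z)^2/B_s$. Let $Z_g=P(g,z)/P(e,z)$. The mean of $Z_g$ is a normalised matrix coefficient of the regular representation, so $\mathbb E Z_g\le\tau/2$ for some $g\in F$. Hence $\mathbb P(Z_g\le\tau)\ge1/2$.

On the other hand $\mathbb EZ_g^2=1$, and $Z_g$ is bounded by the Harnack inequality. Hence $\mathbb P(Z_g\ge1/2)\gtrsim1$. The first event implies separation if $P(g,y)/P(e,y)\ge2J\tau$, and the second implies it otherwise. ∎

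The next lemma is a coarse version of the Hardy inequality attached to a geometric mean of two superharmonic functions [DFP]. It is proved by an upcrossing argument.

**Lemma 3.3.** *Let $u=P(\cdot,y)$, $v=P(\cdot,z)$ and $\theta\in(0,1)$. Then for all $x$,*
$$\sum_{w\text{ separates }y,z}P(x,w)u(w)^{1-\theta}v(w)^\theta\lesssim_\theta u(x)^{1-\theta}v(x)^\theta.$$

*Proof.* By symmetry, it suffices to sum over the $w$ with $\rho(wg)\le\rho(w)/2J$ for some $g\in F$. Fix $t>0$, and let $S$ be a finite set of such points on which $t\le\rho<2t$. Put
$$U(x)=\sum_{w\in S}P(x,w)u(w),\qquad A=\sup U/u.$$
The Harnack bound shows that $A<\infty$. By Lemma 3.1(b) and (a),
$$U(x)\le C_0\sum_w\sigma_x^S(w)U(w)\le\frac{C_0A}{t}\sum_w\sigma_x^S(w)v(w)\le\frac{C_0^2A}{t}v(x).$$
In particular $U\le C_0^2Au/J$ on $S'=\{\rho\le t/J\}$. Every $w\in S$ has $wF\cap S'\ne\emptyset$. So (c), the Harnack bound and (a) give
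$$U(x)\le\sum_{w}\sigma_x^{S'}(w)\big(C_0U(w)+Cu(w)\big)\le\big(A/2+CC_0\big)u(x).$$
Thus $A\lesssim1$ and $U\lesssim\min(u,v/t)$. Let $S$ exhaust the points under consideration, multiply by $(2t)^\theta$, and sum over $t\in2^{\mathbb Z}$. ∎

*Proof of Proposition 1.4.* By Lemma 3.2,
$$B_s^3\lesssim\sum_{y,z}\ \sum_{w\text{ separates }y,z}P(e,w)^2P(w,y)^2P(w,z)^2.$$
Apply (3.2) to the pair $(y,z)$, and its square root to the pairs $(e,y)$ and $(e,z)$. The summand is then
$$\lesssim p^2\,P(y,z)\sqrt{P(e,y)P(e,z)}\cdot P(e,w)\sqrt{P(w,y)P(w,z)}.$$
Lemma 3.3 with $\theta=1/2$ gives $B_s^3\lesssim p^2\,P*P*P(e)$. With $q=-p'$, (2.2) turns this into $-q'\gtrsim q^3/p^2$.

Suppose that $p\to\infty$ as $s\downarrow\delta$. Then $q\to\infty$ as well, and integrating $(1/q)'\gtrsim(1/p)'$ from $\delta$ gives $-p'\lesssim p$. This forces $p$ to be bounded, a contradiction. So $p$ is bounded, $(q^{-2})'\gtrsim1$, and
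$$q(s)\lesssim(s-\delta)^{-1/2}.\tag{3.3}$$

Let $n$ be large and $n/4\le k\le n/2$. Cutting twice bounds $a_n$ by a bounded sum of terms $a_{k+i}*a_j*a_{k+i'}$ with $i,i'=O(1)$. By (2.3), Cauchy–Schwarz and joining,
$$\|a_n\|_\infty\lesssim\max_{i=O(1)}\|a_{k+i}\|_2^2\lesssim\sum_{i=O(1)}a_{2k+i}(e).$$
Averaging over $k$, we get
$$\|a_n\|_\infty\lesssim\frac1n\sum_{n/3\le j\le2n}a_j(e)\lesssim n^{-2}q(\delta+1/n).$$
This proves item 2. With (3.3) and (2.1), it also proves item 1.

For item 3, Lemma 3.3 with $x=y=e$ and exponent $1-\theta$ reads
$$\sum_{w\text{ separates }e,z}P(w)^{1+\theta}P(w,z)^{1-\theta}\lesssim P(z)^{1-\theta}.$$
Multiply by $P(z)^{1+\theta}$ and use $P(z)\gtrsim P(w)P(w,z)$ on the left:
$$\sum_{w\text{ separates }e,z}P(w)^{2+2\theta}P(w,z)^2\lesssim P(z)^2.$$
Summing over $z$ and using Lemma 3.2 gives $\sum_wP_s(w)^{2+2\theta}\lesssim_\theta1$. Now let $s\downarrow\delta$. ∎

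### 3.2. Proof of Proposition 1.5

#### 3.2.1. Notations and first estimates

From now on $P=P_\delta$ and $s=\delta+\varepsilon$ with $0<\varepsilon\le1$. Put $Q=P*P_s$ and $V_\varepsilon=Q(e)$. By joining, $Q\lesssim\sum_n\min(1+n,\varepsilon^{-1})a_n$. Interpolating in Proposition 1.4 gives $\|a_n\|_r\lesssim(1+n)^{-3/2+3/(2r)}$, whence
$$\|Q\|_r\lesssim\varepsilon^{-\frac12-\frac3{2r}}\qquad(3<r\le\infty).\tag{3.4}$$
The function $P_s*P$ has the same norms. In particular $\sqrt\varepsilon\,V_\varepsilon$ is bounded.

Define the probability measures
$$m_\varepsilon=V_\varepsilon^{-1}\sum_{(\alpha,\beta)\in\Delta}e^{-\delta|\alpha|-s|\beta|}\,\mathsf D_{(\alpha,\beta)}.$$
Inserting $\sum_\alpha\chi\circ\alpha=1$ along $[o,\gamma]$ and setting $\beta=\alpha\gamma$, we find
$$\int_0^\infty e^{-\varepsilon R}\Theta(R)\,dR=\sum_{\gamma\in N}e^{-\delta|\gamma|}\int_0^{|\gamma|}e^{-\varepsilon t}dt=(1+O(\varepsilon))\,V_\varepsilon\int\kappa\,dm_\varepsilon.\tag{3.5}$$
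If $\sqrt\varepsilon\,V_\varepsilon\to0$, monotonicity of $\Theta$ gives the proposition with $c_*=0$. Otherwise, we let $\varepsilon\to0$ along any sequence such that
$$V_\varepsilon\gtrsim\varepsilon^{-1/2}.\tag{3.6}$$
Constants may depend on this sequence. Note that (3.6) implies $\|P\|_2=\infty$.

#### 3.2.2. The conformal measure

**Lemma 3.4.** *There is a unique admissible probability measure $m$. Along the sequence, $m_\varepsilon\to m$ and $\kappa(\alpha^{-1},\beta^{-1})\,m_\varepsilon\to\bar\kappa\,m$, where $\bar\kappa=\int\kappa\,dm$.*

*Proof.* Uniqueness follows from a second moment estimate of the kind used for intersections of Markov chains [LPS]. Let $\mu\neq0$ be admissible and set
$$S_s=B_s^{-1}\sum_{(\alpha,\beta)\in\Delta}e^{-\varepsilon(|\alpha|+|\beta|)}\mathbf 1_{O_{c_0}(\alpha)\times O_{c_0}(\beta)}.$$
If the shadows of $\alpha$ and $\alpha'$ meet and $|\alpha|\le|\alpha'|$, then $|\alpha'|\ge|\alpha|+|\alpha^{-1}\alpha'|-C$. Expand $S_s^2$ and apply (2.4) to the longer element in each coordinate. This gives
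$$\int S_s^2\,d\mu\lesssim B_s^{-2}\sum_{w,w'}\big(P_s(w)+P_s(w')\big)^2P_s(w,w')^2\le4.$$

Let $\mu_0$ be a limit point of the probability measures $B_s^{-1}\sum_\Delta e^{-s(|\alpha|+|\beta|)}\mathsf D_{(\alpha,\beta)}$. Since $B_s\to\infty$, it lives on $(\partial X)^2$. The shadow of a distant point lies in a small neighbourhood of that point in $\overline X$. So (2.6) gives, for continuous $\psi\ge0$,
$$\int\psi\,d\mu_0\lesssim\limsup\int\psi S_s\,d\mu\lesssim\|\psi\|_{L^2(\mu)}.$$
Thus $\mu_0\ll\mu$ for every non-zero admissible $\mu$. If $\mu\neq\mu'$ were admissible probability measures, the two measures $(\mu-\mu')^\pm$ would be non-zero, admissible and mutually singular. This is impossible.

As in Patterson's construction, any limit point of $m_\varepsilon$ lives on $(\partial X)^2$ and is conformal. Its kernel $f$ is the limit of $Q/V_\varepsilon$, which is bounded by (3.4) and (3.6). Hence $m_\varepsilon\to m$.

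For fixed $\gamma$, the points $(\gamma\alpha)^{-1}$ and $\alpha^{-1}$ stay at bounded distance. So the limit points of $\kappa(\alpha^{-1},\beta^{-1})m_\varepsilon$ are conformal too. They are dominated by a multiple of $m$, hence proportional to $m$. Their mass is $\bar\kappa$, because $m_\varepsilon$ is invariant under $(\alpha,\beta)\mapsto(\alpha^{-1},\beta^{-1})$. ∎

By uniqueness, $m$ and its kernel $f$ are symmetric. The support of $m$ is invariant under $N\times N$, hence full. We also have
$$\sum_yP_s(w,y)f(y,x)\lesssim\varepsilon^{-1}\qquad(w,x\in G).\tag{3.7}$$
Indeed, $|\gamma|+b_\xi(\gamma)=2d(\gamma,[o,\xi))+O(1)$ and $2\delta>h$. So $\sum_{\gamma\in\Gamma} e^{-s|\gamma|-\delta b_\xi(\gamma)}\lesssim\varepsilon^{-1}$ uniformly in $\xi$. Integrating against $e^{-\delta b_\eta(\beta)}dm$ gives (3.7) for $w=e$, which suffices.

#### 3.2.3. The limit as a volume

A *triangle* is a point $z=(\xi_i,\eta_i)_{i\in\mathbb Z/3}$ of $\overline X^6$ with $(\eta_i|\xi_{i+1})<\infty$ for all $i$. Its *vertices* are the pairs $(\xi_i,\eta_i)$ and its *sides* are $L_i=[\eta_i,\xi_{i+1}]$. The group
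$$\Lambda=\{(\gamma_1,\gamma_2,\gamma_3)\in\Gamma^3:\ \bar\gamma_1=\bar\gamma_2=\bar\gamma_3\}$$
acts on triangles, with $\gamma_i$ moving both ends of $L_i$. It preserves the measure
$$d\Omega=\prod_ie^{2\delta(\eta_i|\xi_{i+1})}\,dm(\xi_i,\eta_i).$$
It also preserves the measure
$$d\Omega_\varepsilon=V_\varepsilon^{-2}\,e^{-\delta b_{\eta_1}(\alpha_2)-s\,d(\beta_2,\alpha_3)-\delta b_{\xi_1}(\beta_3)}\,dm(\xi_1,\eta_1),$$
in which the last two vertices $(\alpha_2,\beta_2)$ and $(\alpha_3,\beta_3)$ run over $\Delta$ with counting measure.

Let $\check m_\varepsilon$ be $m_\varepsilon$ with its coordinates exchanged. The density of $\Omega_\varepsilon$ with respect to $m\otimes m_\varepsilon\otimes\check m_\varepsilon$ is $e^{2\delta(\eta_1|\xi_2)+2s(\eta_2|\xi_3)+2\delta(\eta_3|\xi_1)}$. Hence $\Omega_\varepsilon\to\Omega$ vaguely.

Consider the bounded invariant function $W=\kappa(\alpha_3^{-1}\beta_2,\beta_3^{-1}\xi_1)$. On a compact set of triangles, $W-\kappa(\alpha_3^{-1},\beta_3^{-1})\to0$ uniformly as $|\alpha_3|,|\beta_3|\to\infty$. So Lemma 3.4 also gives $W\Omega_\varepsilon\to\bar\kappa\,\Omega$.

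The triangles with $\alpha_2=\beta_2=1$ and $\alpha_3=\beta_3=\gamma\in\Gamma$ form a fundamental domain for $\Omega_\varepsilon$. Let $\overline\Omega_\varepsilon$ be the restriction to this domain. Its mass is $V_\varepsilon^{-2}\sum_yP_s(y)f(y,e)\lesssim1$. On the domain, $We^{-\delta|\gamma|-\delta b_{\xi_1}(\gamma)}=\chi[\gamma^{-1},\gamma^{-1}\xi_1]$. Summing over $\gamma$ integrates $e^{-\varepsilon t+O(\varepsilon)}$ along the ray $[o,\xi_1)$, so
$$\int W\,d\overline\Omega_\varepsilon=\frac{1+O(\varepsilon)}{\varepsilon V_\varepsilon^2}.\tag{3.8}$$

Let $A_K$ be the compact set of triangles whose sides all pass within $K$ of $o$. Call the elements of $\Lambda A_K$ *$K$-thin*. For $\boldsymbol\gamma\in\Gamma^3$,
$$(\Omega+\Omega_\varepsilon)(A_K\cap\boldsymbol\gamma A_K)\lesssim_Ke^{-\delta(|\gamma_1|+|\gamma_2|+|\gamma_3|)}.\tag{3.9}$$
Indeed, on this set the densities above are bounded, and one end of each $L_i$ lies in a shadow of $\gamma_i$. It remains to apply (2.4), which also holds for $m_\varepsilon$ with $Q/V_\varepsilon$ in place of $f$.

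The right-hand side of (3.9) sums over $\Lambda$ to $\|P\|_3^3<\infty$. So $\Omega$-almost every triangle is sent into each $A_K$ by only finitely many elements of $\Lambda$. As $\Lambda$ is torsion-free, $\Omega$ has a measurable fundamental domain. Let $\overline\Omega$ be the restriction to it, and $I$ its total mass. By Lemma 3.4, $I$ and $\bar\kappa$ do not depend on the sequence.

Choose a continuous $\varphi$ with $\mathbf 1_{A_K}\le\varphi\le\mathbf 1_{A_{K+1}}$, and put $\Phi_K=\sum_{\boldsymbol\gamma\in\Lambda}\varphi\circ\boldsymbol\gamma$. Then
$$\int W\,(\Phi_K\wedge1)\,d\overline\Omega_\varepsilon=\int\frac{W\varphi}{\Phi_K\vee1}\,d\Omega_\varepsilon\ \longrightarrow\ \bar\kappa\int(\Phi_K\wedge1)\,d\overline\Omega.$$
To justify the limit, truncate the sum defining $\Phi_K$. This makes $\varphi/(\Phi_K\vee1)$ continuous, with an error that is uniformly small by (3.9). The same argument without $W$ shows that $I<\infty$.

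The last ingredient is proved in Section 3.2.4.

**Lemma 3.5.** $\displaystyle\lim_{K\to\infty}\limsup_{\varepsilon}\ \overline\Omega_\varepsilon(z\text{ is not }K\text{-thin})=0.$

With (3.8), it gives $(\varepsilon V_\varepsilon^2)^{-1}\to\bar\kappa I$ along every sequence satisfying (3.6). The function $\sqrt\varepsilon\,V_\varepsilon$ is bounded and continuous, so its limit points at $0$ form an interval. This interval contains exactly one non-zero point. Therefore $\sqrt\varepsilon\,V_\varepsilon\to(\bar\kappa I)^{-1/2}$ as $\varepsilon\to0$. By (3.5), Karamata's theorem and the monotone density theorem, Proposition 1.5 holds with
$$c_*=\frac12\sqrt{\frac{\bar\kappa}{\pi I}}.\tag{3.10}$$
∎

#### 3.2.4. Proof of Lemma 3.5

We push the two finite vertices to infinity and use the finiteness of $\overline\Omega$.

*Step 1: extending the sides.* Given $z$ in the support of $\Omega_\varepsilon$, sample $(\xi,\eta)$ and $(\xi',\eta')$ independently from $m$, and set
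$$z'=(\xi_1,\eta_1,\ \alpha_2\xi,\beta_2\eta,\ \alpha_3\xi',\beta_3\eta').$$
Let $\mathcal A$ be the event that the four products
$$(\eta_1|\alpha_2\xi)_{\alpha_2},\quad(\alpha_3|\beta_2\eta)_{\beta_2},\quad(\beta_2\eta|\alpha_3\xi')_{\alpha_3},\quad(\xi_1|\beta_3\eta')_{\beta_3}$$
are at most $c_0$. By (2.5) applied twice, $\mathcal A$ has probability $\gtrsim1$ given $z$. On $\mathcal A$, each side $L_i'$ of $z'$ is at bounded Hausdorff distance from the union of $L_i$ and the new rays attached to its finite ends.

For an ideal triangle $z'$, let
$$\Psi(z')=V_\varepsilon^{-2}\sum e^{-\varepsilon d(\beta_2,\alpha_3)},$$
the sum being over all $(\alpha_2,\beta_2),(\alpha_3,\beta_3)\in\Delta$ from which $z'$ can arise on $\mathcal A$. The image of $(\Omega_\varepsilon\otimes m\otimes m)|_{\mathcal A}$ under the extension is at most $\Psi\Omega$. This follows from the conformality of $m$ and the inequality $b_\eta(a)+d(a,a')+b_\xi(a')\ge-2(\xi|\eta)$, applied to each side.

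The construction is $\Lambda$-equivariant. Writing $\mathbf P=\overline\Omega_\varepsilon\otimes m\otimes m$, we get for all $A>0$
$$\mathbf P(\mathcal A,\ \Psi(z')\le A,\ z'\text{ not }K\text{-thin})\le A\,\overline\Omega(\text{not }K\text{-thin}).\tag{3.11}$$
The right-hand side tends to $0$ as $K\to\infty$, since $I<\infty$.

*Step 2: counting visits.* Under $\mathbf P$, write $x=e$ and $y=\bar\gamma$. The configuration consists of the *middle segment* $[o,\gamma]$ and three pairs of rays. The old pair starts above $(x,y)$, and the two new pairs start above $(x,x)$ and $(y,y)$.

A *visit* to $w\in G$ is a lift of $w$ within a fixed distance of one of these pieces. The $\mathbf P$-integral of a number of visits is bounded by a constant times $V_\varepsilon^{-2}\lesssim\varepsilon$, times the sum over $y$ of a product of the following factors.

- The middle segment contributes $P_s(x,y)$. If it visits $w$, it contributes $P_s(x,w)P_s(w,y)$ instead.
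- A pair of rays starting above $(u,u')$ and visiting $(w,w')$ contributes $P(u,w)P(u',w')f(w,w')$. A ray with no prescribed visit has $w=u$.
- If a ray visits $w_1$ and then $w$, its factor $P(u,w)$ becomes $P(u,w_1)P(w_1,w)$.
- Weighting a stretch of ray by $e^{-\varepsilon\cdot\text{length}}$ turns its factor $P$ into $P_s$.

The rules for rays hold because $b_\xi(a)=d(a,a')+b_\xi(a')+O(1)$ when $a'$ is near $[a,\xi)$. Below we drop factors $f\lesssim1$ when they are not needed. By translation invariance, we may fix any one variable in a sum in place of $x$.

*Step 3: $\Psi(z')$ is tight.* Each term of $\Psi(z')$ consists of visits of $L_1'$ and $L_2'$ to some $w$, and visits of $L_2'$ and $L_3'$ to some $w'$. Along $L_2'$, the visit to $w$ comes first, up to a bounded error.

Let $Y_1$ count the common visits of $L_1'$ and $L_2'$ with weight $e^{-\varepsilon t}$, where $t$ is the distance from the visit on $L_2'$ to the middle segment. Define $Y_3$ similarly with $L_3'$. The integral of $Y_1$ over $\mathcal A$ is
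$$\lesssim\varepsilon\sum_{y,w}P(x,w)\big[f(w,y)+f(x,y)\big]\big[P_s(x,w)P_s(w,y)+P_s(x,w)P_s(x,y)+P_s(x,y)P_s(y,w)\big].$$
For the first two terms of the last bracket, sum over $y$ by (3.7), and then over $w$ by (3.4). The third term gives sums bounded by $\|Q\|_\infty\sum_gP_s(g)f(g,e)$. So the integral is $\lesssim\varepsilon^{-1/2}$, and the same holds for $Y_3$.

The terms of $\Psi(z')$ whose two visits on $L_2'$ are not on the same new ray add up to $\lesssim\varepsilon Y_1Y_3$. Let $V_\varepsilon^{-2}Y$ be the sum of the other terms. By symmetry, consider the ray starting above $x$, which visits $w'$ and then $w$. By Hölder's inequality, (3.4) and Proposition 1.4,
$$\int_{\mathcal A}Y\,d\mathbf P\lesssim\varepsilon\sum_{y,w,w'}P_s(x,y)P(x,w)P(x,w')P_s(w',w)P(y,w')\le\varepsilon\|Q\|_{10/3}^2\|P\|_{5/2}\lesssim\varepsilon^{-9/10}.$$
Markov's inequality now gives, for $A\ge1$,
$$\mathbf P(\mathcal A,\ \Psi(z')>A)\lesssim A^{-1/2}.\tag{3.12}$$

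*Step 4: the new rays do not create thinness.* Suppose that $\mathcal A$ holds and that $z'$ is $K$-thin, while $z$ is not $(K+C)$-thin, for a large constant $C$. Then the three sides of $z'$ visit a common $w$ within distance $K+C$, and at least one of these visits is on a new ray.

If the visit of $L_2'$ is on a new ray, the measure of this event is
$$\lesssim_K\varepsilon\sum_{y,w}P_s(x,y)P(x,w)^2P(y,w)\le\varepsilon\|Q\|_4\|P\|_{8/3}^2\lesssim\varepsilon^{1/8}.$$
Otherwise the middle segment visits $w$, and so does the new ray of $L_1'$, say. Writing $f(g)=f(g,e)$, the measure is then
$$\lesssim_K\varepsilon V_\varepsilon\sum_gP(g)P_s(g)f(g)\lesssim\varepsilon^{1/2}\Big(\sum_gP_s(g)f(g)\Big)^{1/4}\Big(\sum_gP(g)^{7/3}\Big)^{3/4}\lesssim\varepsilon^{1/4}.$$

Together with (3.11) and (3.12), this shows that
$$\limsup_\varepsilon\overline\Omega_\varepsilon(\text{not }(K+C)\text{-thin})\lesssim A\,\overline\Omega(\text{not }K\text{-thin})+A^{-1/2}.$$
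Let $K\to\infty$ and then $A\to\infty$. ∎

### 3.3. Proof of Proposition 1.6

Since $c_*>0$, (3.6) holds and Lemma 3.4 provides $m$.

**Lemma 3.6.** *Let $\mu$ be a Radon measure on $(\partial X\times\mathbb R)^2$, with coordinates $(\xi,t,\eta,t')$, such that $e^{\delta(t+t')}\mu$ is $\Delta$-invariant. Suppose that*
$$\int e^{-\delta b_\xi(\alpha)-\delta b_\eta(\beta)}\,\mathbf 1_{U}(t+b_\xi(\alpha))\,\mathbf 1_{U'}(t'+b_\eta(\beta))\,d\mu\lesssim1\tag{3.13}$$
*uniformly over $\alpha,\beta\in\Gamma$ and unit intervals $U,U'$. Then $\mu$ is a multiple of $m\otimes dt\,dt'$.*

*Proof.* Restrict the second factor to a relatively compact Borel set, and project onto the first factor. Multiplied by $e^{\delta t}$, the resulting measure is $N$-invariant. By ergodic decomposition and Theorem 2.1, the projection is a mixture of measures $\sigma\otimes e^{(\lambda-\delta)t}dt$. Its mass on $\partial X\times U$ is bounded uniformly in $U$, which forces $\lambda=\delta$ almost everywhere.

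So $\mu$ is invariant under translations of $t$, and likewise of $t'$. Thus $\mu=\mu'\otimes dt\,dt'$. The measure $\mu'$ is conformal, and it is admissible by (3.13). Lemma 3.4 concludes. ∎

Fix $\psi\in C_c(\mathbb R)$ with $\psi\ge0$ and $\int\psi=1$. Put
$$v_R(g)=\sum_{\bar\gamma=g}\psi(|\gamma|-R)e^{-\delta|\gamma|},\qquad H(R)=v_R(e).$$
We first show that $H$ is asymptotically convex. Let $R,R'\to\infty$ with $R\asymp R'$, and consider
$$\mu_{R,R'}=R^{3/2}\sum_{(\alpha,\beta)\in\Delta}e^{-\delta(|\alpha|+|\beta|)}\,\mathsf D_{(\alpha,|\alpha|-R,\beta,|\beta|-R')}.$$
The measure $e^{\delta(t+t')}\mu_{R,R'}$ is $\Delta$-invariant. By Proposition 1.4 and (2.1), $\|a_k*a_l\|_\infty\lesssim(1+k+l)^{-3/2}$. So the family is vaguely precompact and its limit points satisfy (3.13). By Lemma 3.6, they are multiples of $m\otimes dt\,dt'$.

Testing $\mu_{R,R'}$ against $\psi(t)\psi(t')$ gives $R^{3/2}\langle v_R,v_{R'}\rangle$. Now test it against
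$$e^{2\delta(\xi|\eta)}\,\chi(a)\,\psi\big(t+t'-2(\xi|\eta)\big),$$
where $a$ is the point of $[\xi,\eta]$ with $b_\xi(a)=-t$. This function has compact support and is continuous near $(\partial X\times\mathbb R)^2$. Its integral against $m\otimes dt\,dt'$ is $\bar\kappa$. Its integral against $\mu_{R,R'}$ is $R^{3/2}H(R+R')$, as one sees by inserting $\sum_\alpha\chi\circ\alpha=1$ at time $R$ on $[o,\gamma]$. Therefore
$$H(R+R')=\bar\kappa\,\langle v_R,v_{R'}\rangle+o(R^{-3/2}).$$
Since $2\langle v_R,v_{R'}\rangle\le\|v_R\|^2_2+\|v_{R'}\|_2^2$, we obtain, uniformly for $0\le u\le T/2$,
$$2H(T)\le H(T-u)+H(T+u)+o(T^{-3/2}).\tag{3.14}$$

Proposition 1.5 gives $\int_T^\infty H\sim2c_*T^{-1/2}$. Average (3.14) over $u\in[0,\theta T]$, let $T\to\infty$ and then $\theta\to0$. This gives $\limsup T^{3/2}H(T)\le c_*$. Averaging $H(T)\ge2H(T+u)-H(T+2u)-o(T^{-3/2})$ in the same way gives the matching lower bound. Hence $T^{3/2}H(T)\to c_*$.

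It remains to identify the limit points of $\mathcal E_T$. Lift $\mathcal E_T$ to the measure
$$T^{3/2}\sum_{\gamma\in N}e^{-\delta|\gamma|}\int_{\mathbb R}\mathsf D_{(\gamma,\,t,\,\gamma^{-1},\,|\gamma|-T-t)}\,dt.$$
For $(\alpha,\beta)\in\Delta$, the map $\gamma\mapsto\alpha\gamma\beta^{-1}$ is a bijection of $N$. By (1.1), the limit points of the lifts thus have the invariance required in Lemma 3.6. They satisfy (3.13) by (1.1) and the bound on $\|a_n\|_\infty$. So every limit point of $\mathcal E_T$ is a multiple of $m\otimes dt$. Testing against $\psi(t)$ shows that the multiple is $c_*$. ∎

## Appendix A. Two examples

**A free deck group gives $c_*>0$.** Let $G$ be free and non-abelian. Any path in $N\backslash X$ between orbit points $x$ and $y$ passes near each vertex $w$ of the geodesic $[x,y]$ of the Cayley tree. So $P_s(x,y)\lesssim P_s(x,w)P_s(w,y)$. Splitting triples at their centre gives $P_s^{*3}(e)\lesssim B_s^3$, that is $(q^{-2})'\lesssim1$. Since $V_\varepsilon\ge B_s$, (3.6) follows once we know that $\|P\|_2=\infty$.

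The sums of $P^2$ over spheres of the tree are submultiplicative up to a constant. If $\|P\|_2<\infty$, they decay exponentially, and $\|P\|_{\rm op}<\infty$ by Haagerup's inequality [Ha]. Cutting at $n$ points then gives
$$\frac1{n!}\sum_{\gamma\in N}|\gamma|^ne^{-\delta|\gamma|}\le C^nP^{*(n+1)}(e)\le C_1^{n+1}.$$
So $P_s(e)$ would be finite for some $s<\delta$, which is absurd.

**An infinite centre gives $c_*=0$.** Suppose that $c_*>0$ and that $G$ has infinite centre. Let $\bar\zeta$ be central. Then $(\zeta,1)$ normalises $\Delta$, so $(\zeta,1)\cdot m$ is admissible and hence a multiple of $m$. The multiple is $1$ because $f$ is bounded. The same holds for $(1,\zeta)$, so $(\zeta,1,1)$ preserves $\Omega$.

The centre therefore acts on the space of triangles modulo $\Lambda$, preserving the finite measure $\overline\Omega$. By (3.9), the image of $A_K$ meets its translate by $\bar\zeta$ in measure $\lesssim\sum_wP(w\bar\zeta)P(w)^2$. This tends to $0$ as $\bar\zeta\to\infty$, since $P\in\ell^3$. For large $K$ the image of $A_K$ has positive measure, so this contradicts the finiteness of $\overline\Omega$.
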